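# A sharp and local metastability transition on transitive networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the off-critical behaviour of the Ferrari–Galves–Grigorescu–Löcherbach system of spiking neurons, and of the contact process, on all large vertex-transitive graphs of bounded degree. The threshold is the critical leak rate of the local limit. Above it, the extinction time is logarithmic and asymptotically deterministic. Below it, the extinction time is exponential in the number of vertices and asymptotically memoryless. We also prove the analogue of Schramm's locality conjecture for both models on unimodular transitive graphs. No assumption is made on growth or expansion.

## 1. Introduction

### 1.1 Results

Unless stated otherwise, graphs $G=(V,E)$ are connected and vertex-transitive, of finite degree $d\ge2$, with a fixed vertex $o$. Let $\xi_t^A$ be the set of active vertices at time $t$, started from $A$. Each active vertex *leaks*, that is, becomes inactive, at rate $\gamma>0$. It also *fires*, according to one of two rules.

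- **Spiking neurons** [1]. At rate 1 it becomes inactive and activates all its neighbours.
- **Contact process.** It activates each neighbour at rate 1. In the usual notation, $\lambda=1/\gamma$.

Every statement below applies to both models. For infinite $G$, put
$$\gamma_c(G)=\sup\{\gamma:\ \mathbb P(\xi^o_t\ne\emptyset\ \text{for all }t)>0\}.$$
Comparison with $\mathbb Z$ and with a branching process gives $0<\gamma_c<\infty$. Also put
$$\kappa=-\lim_{t\to\infty}t^{-1}\log\mathbb E|\xi_t^o|,\qquad \rho=\lim_{t\to\infty}\mathbb P(o\in\xi^V_t).$$
We write $G_k\to G$ if, for each $R$, the rooted balls of radius $R$ in $G_k$ and $G$ are eventually isomorphic.

**Theorem 1 (metastability dichotomy).** Let $G_k=(V_k,E_k)$ be finite transitive graphs with $n=|V_k|\to\infty$ and $G_k\to G$. Let $\tau_k$ be the extinction time on $G_k$ started from $V_k$, and let $\kappa,\rho$ refer to $G$.

(a) If $\gamma>\gamma_c(G)$, then $\kappa>0$ and $\tau_k/\log n\to1/\kappa$ in $L^1$. In particular, $\tau_k/\mathbb E\tau_k\to1$ in probability.

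(b) If $\gamma<\gamma_c(G)$, there are $c,C>0$ with $\mathbb P(e^{cn}\le\tau_k\le e^{Cn})\to1$, and
$$\tau_k/\mathbb E\tau_k\ \Longrightarrow\ \mathrm{Exp}(1).$$
Moreover, $|\xi^{V_k}_{t_k}|/n\to\rho>0$ in probability whenever $t_k\to\infty$ and $t_k=o(\mathbb E\tau_k)$.

Every sequence of transitive graphs of bounded degree has a convergent subsequence, so the convergence assumption only serves to name the threshold. The theorem covers tori of any dimension and aspect ratio, and all finite Cayley graphs with a bounded number of generators.

A graph is *unimodular* if it satisfies the mass-transport principle: $\sum_yF(o,y)=\sum_yF(y,o)$ for every automorphism-invariant $F\ge0$. Finite transitive graphs, amenable transitive graphs and Cayley graphs are unimodular [20, Chapter 8].

**Theorem 2 (locality).** If $G_k$ are infinite unimodular transitive graphs and $G_k\to G$, then $\gamma_c(G_k)\to\gamma_c(G)$.

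**Theorem 3 (supercritical sharpness).** If $G$ is infinite, unimodular and transitive and $\gamma<\gamma_c(G)$, there is $c>0$ such that $\mathbb P(\xi^A\text{ dies out})\le e^{-c|A|}$ for every finite $A$.

We do not treat $\gamma=\gamma_c$, unbounded degrees, nonunimodular graphs, or other neuronal activation functions.

### 1.2 Previous results

**Spiking neurons.** Ferrari, Galves, Grigorescu and Löcherbach [1] proved a phase transition on $\mathbb Z$, and Nascimento [5] studied regular trees. André [2] proved metastability on intervals of $\mathbb Z$ for small $\gamma$, and later studied thermalisation there. André and Planche [3] proved deterministic extinction on intervals for $\gamma>1$, and metastability on complete graphs for all $\gamma$. Romaro, Najman and André [4] predicted that the dichotomy holds up to the critical point, and gave numerical evidence in dimensions 2 and 3. Theorem 1 proves this for periodic lattices in every dimension.

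**Contact process.** The dichotomy is known for boxes of $\mathbb Z^d$ [6, 7, 8], using the Bezuidenhout–Grimmett construction [9] in higher dimensions. The threshold is also known for random regular graphs [10] and configuration models [12]. On general graphs of bounded degree, Mountford, Mourrat, Valesin and Yao [11] proved exponential survival and metastability for $\lambda>\lambda_c(\mathbb Z)$, which is usually far from the threshold.

Jahnel, Lüchtrath and Mönch [12] asked when the threshold for exponential survival equals the critical value of the local limit, and proved one inequality in general. Theorem 1(b) gives the other inequality, and the limiting density, for transitive graphs.

Exponential decay in the extinction phase is due to Aizenman and Jung [13] for the contact process on transitive graphs. Swart [14] gave another proof, which Campailla and Swart [15] extended to additive systems on groups. Theorem 1(a) follows fairly directly from these methods. The main new results are Theorems 1(b), 2 and 3.

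**Percolation.** For Bernoulli percolation, the analogues of our three theorems are due to Easo [16], Easo and Hutchcroft [17], and Diskin, Easo, Radhakrishnan, Sudakov and Tassion [18]. They concern unoriented connectivity and do not apply to these processes. Our proofs do not use them or the structure theory of groups.

### 1.3 Method

Section 3 shows that a small improvement of the rates pays for occasionally replacing the process by a union of many independent copies. Section 4 shows that this "boosted" process loses almost no volume and gains at its boundary. The gain comes from Hamidoune's method of atoms in additive combinatorics [19].

Combined with a time-dependent version of Swart's exponential transform [14], this gives a renormalisation that works on any unimodular transitive graph (Section 5). A last-exit inequality then makes the extinction bounds exponential in the volume (Section 6). That step is inspired by the counting of "touches" in [18] and by the last-exit formula for random walk capacity.

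## 2. Preliminaries

Fix $\gamma$ and $d$. Constants $c,C>0$ depend only on these unless stated otherwise.

### 2.1 Marks, paths and duality

A *mark* is a pair $m=(x,S)$. The leak marks are $(x,\emptyset)$. The firing marks are $(x,\{y:y\sim x\})$ for neurons, and $(x,\{x,y\})$ with $y\sim x$ for the contact process. A mark acts by $mA=(A\setminus\{x\})\cup S$ if $x\in A$, and by $mA=A$ otherwise.

For $|\varepsilon|\le\min(1/2,\gamma/6)$, let $\mathbb P_\varepsilon$ be the law under which marks arrive as independent Poisson processes, each firing mark at rate $1+\varepsilon$ and each leak mark at rate $\gamma-3\varepsilon$. All parameters below are assumed to lie in this interval. Thus $\mathbb P_0$ is our model, and $\mathbb P_\varepsilon$ is a time change of the model with leak rate $(\gamma-3\varepsilon)/(1+\varepsilon)$.

An *open path* is a right-continuous trajectory that stays put except at marks at its current site. At such a mark $(x,S)$ it must move to a point of $S$. Then $\xi_t^A$ is the set of endpoints at time $t$ of open paths from $A$.

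In the dual process $\hat\xi$, the mark $(x,S)$ sends $B$ to $B\cup\{x\}$ if $B\cap S\neq\emptyset$, and to $B\setminus\{x\}$ otherwise. We write $X$ for either of $\xi,\hat\xi$, and use a hat for quantities that refer to the other. Put
$$q_t(A,B)=\mathbb P(X_t^A\cap B=\emptyset),\qquad q_t(A)=q_t(A,V),\qquad \mu(t)=\mathbb E|X^o_t|.$$
A superscript indicates $\varepsilon$ when needed. Reading the marks backwards gives $q_t(A,B)=\hat q_t(B,A)$.

Both processes are additive: $X^{A\cup B}=X^A\cup X^B$. Hence $\mu$ is submultiplicative. Mass transport gives $\mu=\hat\mu$ on unimodular graphs.

From a finite set, both processes are dominated by branching processes with bounded rates and offspring numbers. This gives $\mu(t)\le e^{Ct}$ and justifies the uses of Dynkin's and Duhamel's formulas below. It also shows that fixed-time survival probabilities and mean sizes are continuous in $\varepsilon$ and under $G_k\to G$. In particular, $\mu=\hat\mu$ on limits of unimodular graphs.

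### 2.2 Switching

Let $A$ be finite and let $\omega^1,\omega^2$ be independent families of marks. Run $\xi^A$ with $\omega^1$, and put $\mathcal C=\{(x,t):x\in\xi^A_t\}$. Let $\omega$ consist of the $\omega^1$-marks at points $(x,t)$ with $x\in\xi^A_{t-}$, and the $\omega^2$-marks elsewhere.

The selection is predictable, so $\omega$ has the original law, and it drives the same process $\xi^A$. A path avoiding $\mathcal C$ is $\omega$-open if and only if it is $\omega^2$-open. An $\omega$-open path that meets $\mathcal C$ stays in $\mathcal C$.

It follows that $\xi^{A\cup A'}$ is stochastically contained in the union of independent copies of $\xi^A$ and $\xi^{A'}$. In particular, for $X=\xi$,
$$q_t(A\cup A',B)\ge q_t(A,B)\,q_t(A',B).\tag{1}$$
It also follows that, for any deterministic family $\mathcal P$ of trajectories on $[0,T]$,
$$\mathbb P(\xi^A_T=\emptyset,\ \text{some path in }\mathcal P\text{ is open})\le q_T(A)\,\mathbb P(\text{some path in }\mathcal P\text{ is open}).\tag{2}$$

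### 2.3 Improving the rates

Let $\mathcal L_\varepsilon$ and $P_t^\varepsilon$ be the generator and semigroup of $X$, and let $\mathcal L'=\partial_\varepsilon\mathcal L_\varepsilon$. Write $\Delta_mf(A)=f(mA)-f(A)$, using the action appropriate to $X$, and $\Gamma f=\sum_m|\Delta_mf|$. For increasing $f$,
$$\mathcal L'f\ge\Gamma f.\tag{3}$$
Indeed, put $Df(A)=\sum_{x\in A}(f(A)-f(A\setminus\{x\}))$. Leaks contribute $3Df$ to the left side and $Df$ to the right side. The negative parts of the firing increments sum to at most $Df$.

Given a finite $A$, a set $B$ and a horizon $T$, let $Y_t$ be the set of vertices whose activity at time $t$ would make $X_T$ meet $B$. It depends only on the marks in $(t,T]$. Define the *pivotal intensity*
$$\pi(t)=\mathbb E\sum_m\big|\mathbf 1\{mX_t^A\cap Y_t\ne\emptyset\}-\mathbf 1\{X_t^A\cap Y_t\neq\emptyset\}\big|.$$

The next lemma holds on any graph of degree $d$, even a disconnected one. It therefore applies to systems of independent copies.

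**Lemma 4.** Let $A$ be finite, and let $F$ be increasing with bounded increments.

(a) $\mathbb E_\varepsilon F(X_T^A)$ is increasing in $\varepsilon$. If $0\le F\le1$, its derivative is at least $c\operatorname{Var}_\varepsilon F(X_T^A)$.

(b) $-\partial_\varepsilon q_T(A,B)\ge\int_0^T\pi(t)\,dt$.

(c) Suppose that adding one vertex increases $P_t^\varepsilon F$ by at most $M$, for all $t\le T$. Then, for $\alpha>0$ and $0\le a\le c\alpha/M$,
$$\mathbb E_{\varepsilon+\alpha}\,e^{-aF(X_T^A)}\le\exp\big(-a\,\mathbb E_\varepsilon F(X_T^A)\big).$$

*Proof.* Put $f_t=P^\varepsilon_{T-t}F$. Duhamel's formula reads $\partial_\varepsilon P_TF=\int_0^TP_t\mathcal L'f_t\,dt$, so (3) gives monotonicity. If $0\le F\le 1$, the martingale $f_t(X_t)$ has jumps of size at most 1. Its variance is then at most $C\int_0^T P_t\Gamma f_t\,dt$, which proves (a).

For (b), take $F=\mathbf 1\{\cdot\cap B\ne\emptyset\}$, so that $f_t=\mathbb E\mathbf 1\{\cdot\cap Y_t\neq\emptyset\}$, and apply (3) inside this expectation.

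For (c), note that $|\Delta_mf_t|\le dM$, and that $e^{-z}-1+z\le z^2$ for $|z|\le1$. Hence
$$(\partial_t+\mathcal L_{\varepsilon+\alpha})e^{-af_t}\le e^{-af_t}\,(-a\alpha+Ca^2M)\,\Gamma f_t\le0.\qquad\square$$

The following lemma and its proof are essentially those of [14, 15].

**Lemma 5.** Let $G$ be infinite with $\mu=\hat\mu$. If $\gamma>\gamma_c$, then $\kappa>0$. If $\gamma<\gamma_c$, then both $\xi^o$ and $\hat\xi^o$ survive with positive probability.

*Proof.* Let $g=\inf_t t^{-1}\log\mu^\varepsilon(t)$, which is the exponential growth rate of both processes. If $g<0$, both die out. It suffices to show that $g\ge0$ implies survival at $\varepsilon+\alpha$ for every $\alpha>0$.

For $\lambda>g$, put $\chi_\lambda=\int_0^\infty e^{-\lambda t}\mu^\varepsilon(t)\,dt\ge1/(\lambda-g)$ and
$$f_\lambda(A)=\chi_\lambda^{-1}\int_0^\infty e^{-\lambda t}\,\mathbb E_\varepsilon|X_t^A|\,dt.$$
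This function has increments in $[0,1]$, vanishes at $\emptyset$ and equals 1 on singletons. It satisfies $\mathcal L_\varepsilon f_\lambda(A)=\lambda f_\lambda(A)-|A|/\chi_\lambda$. A subsequential pointwise limit $f$ as $\lambda\downarrow g$ therefore satisfies $\mathcal L_\varepsilon f\ge0$.

The computation in Lemma 4(c) shows that $e^{-c\alpha f(X_t)}$ is a supermartingale under $\mathbb P_{\varepsilon+\alpha}$. So the extinction probability from $o$ is at most $e^{-c\alpha}$. $\square$

## 3. Boosting

Fix integers $N,J\ge1$ and a real $s\ge1$. Let $\Phi(A)$ be the union of $N$ independent copies of $X_s^A$.

Divide time into *rounds* of length $r=J(s+1)$. In each round, independently, choose a *window* $[v,v+s]$, measured from the start of the round, with
$$v=i(s+1)+U,\qquad i\text{ uniform on }\{0,\dots,J-1\},\quad U\text{ uniform on }[0,1].$$
The *boosted process* $\zeta$ evolves as $X$ outside the windows, and crosses each window by an independent copy of $\Phi$.

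**Lemma 6.** Put $\eta=\exp(-c\alpha J/N)$. For all $L\geq1$ and all sets $A,B$,
$$q^{\varepsilon+\alpha}_{Lr}(A,B)\le\mathbb P_\varepsilon(\zeta^A_{Lr}\cap B=\emptyset)^{(1-\eta)^L}\le\mathbb P_\varepsilon(\zeta^A_{Lr}\cap B=\emptyset)+L\eta.$$
The same holds for random $A,B$ independent of the evolution.

*Proof.* The second inequality follows from $z^\sigma\le z+1-\sigma$ for $z,\sigma\in[0,1]$. Since $z^{1-\eta}$ is concave, the one-round inequality extends to random sets. We can then replace the rounds one at a time, so assume $L=1$.

The law of the window is invariant under time reversal, so by duality we may take $X=\xi$. By monotone limits we may take $A$ finite.

Let $q=q_r(A,B)$, and let $q_{[v]}$ be the corresponding boosted probability given $v$. With $Q=q_s(\xi_v^A,Y_{v+s})$ we have $q=\mathbb EQ$ and $q_{[v]}=\mathbb EQ^N$. Jensen's inequality under the measure with density $Q/q$ gives
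$$\log(q/q_{[v]})\le N\,\mathbb E[Q\log(1/Q)]/q.\tag{4}$$

Condition on $\xi_v^A$ and $Y_{v+s}$. For $t\in[v,v+s]$, the process $z_t=q_{v+s-t}(\xi_t^A,Y_{v+s})$ is a martingale that starts at $Q$ and ends in $\{0,1\}$. Apply Dynkin's formula to $z\log z$. A jump from $z$ to $z'$ contributes its rate times
$$z'\log(z'/z)-z'+z\le|z'-z|\,\big(1+\log_+(z'/z)\big).$$
A mark at $x$ removes at most $x$. With $h=v+s-t$, inequality (1) therefore gives $z'/z\le1/q_h(\{x\})\le C/\min(h,1)$. Hence
$$\mathbb E[Q\log(1/Q)]\le C\int_v^{v+s}\Big(1+\log_+\frac1{v+s-t}\Big)\pi(t)\,dt.\tag{5}$$

Now average over $v$. Almost every $t$ can lie in the window for only one value of $i$, and the logarithm integrates over $U$ to at most 1. So the average of (5) is at most $(C/J)\int_0^r\pi(t)\,dt$.

Let $f(\varepsilon')=-\log q^{\varepsilon'}$ and $\bar f=-\log\mathbb E_vq_{[v]}^\varepsilon$. For $\varepsilon'\ge\varepsilon$, monotonicity and Jensen's inequality give $\mathbb E_v[-\log q_{[v]}^{\varepsilon'}]\ge\bar f$. Combining this with (4), (5) and Lemma 4(b),
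$$\bar f-f(\varepsilon')\le(CN/J)\,f'(\varepsilon').$$
Since $f(\varepsilon)\ge0$, integration gives $f(\varepsilon+\alpha)\ge(1-\eta)\bar f$. $\square$

## 4. A finite-size condition and volume growth

From now on the graph is unimodular, and either finite or infinite. Let $u$ be an integer larger than a constant $u_*(\gamma,d)$, which we increase finitely many times. For $s\ge1$, set
$$N=u,\qquad J=u^3,\qquad r=u^3(s+1),\qquad\delta=\exp(-u^{1/3}).$$

**Condition $\mathsf H(u,s,\varepsilon)$.** For both $X=\xi$ and $X=\hat\xi$, under $\mathbb P_\varepsilon$, the process started from an independent copy of $\Phi(\{o\})$ dies by time $2r$ with probability at most $\delta$.

By Lemma 4(a), the condition persists when $\varepsilon$ increases. By additivity and a union bound over the $u$ copies, it implies
$$q_{2r}(\{o\})\le1-1/(2u).\tag{6}$$
Write $\Psi_t(A)=\Phi(X_t^A)$, with the two stages independent.

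**Lemma 7.** Assume $\mathsf H(u,s,\varepsilon)$. Let $t\le2r$, and let $A$ be finite and nonempty.

(a) $\mathbb E_\varepsilon|\Psi_t(A)|\ge(1-\delta)|A|$ and $\mathbb E_\varepsilon|X_t^A|\ge|A|/(2u)$.

(b) Put $\psi(A)=\mathbb E_{\varepsilon+1/u}|\Psi_t(A)|$. For every $\delta'>0$,
$$\psi(A)\ge(1-\delta-\delta')|A|+\min\big\{\delta'|V|,\ cu^{-3}\psi(\{o\})\big\}.$$

*Proof.* (a) The set $I_y=\{x:y\in\Psi_t(\{x\})\}$ is finite. By the condition for $\hat X$, it is nonempty with probability at least $1-\delta$. When it is nonempty, let $y$ spread unit mass uniformly over it.

By mass transport, each vertex receives expected mass at least $1-\delta$. The total mass received by $A$ is at most $|\Psi_t(A)|$. This proves the first inequality. The second follows in the same way from (6).

(b) The function $b(A)=\psi(A)-(1-\delta-\delta')|A|$ is invariant. It is submodular, because $\psi(A)=\sum_y\mathbb P_{\varepsilon+1/u}(I_y\cap A\ne\emptyset)$. By (a), $b(A)\ge\delta'|A|$.

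Its infimum $b_*>0$ over finite nonempty sets is attained. Indeed, sets with $b\le3b_*/2$ have bounded size. They also have bounded diameter: otherwise they split into two nonempty parts at distance tending to infinity, which gives $b\ge2b_*-o(1)$. So there are finitely many such sets up to automorphism.

Let $\Lambda$ be a minimiser of smallest size. If an image $g\Lambda$ under an automorphism meets $\Lambda$, then
$$b(\Lambda\cap g\Lambda)+b(\Lambda\cup g\Lambda)\le2b_*.$$
So $\Lambda\cap g\Lambda$ is a minimiser, and $g\Lambda=\Lambda$. Thus the images of $\Lambda$ partition $V$. If $\Lambda=V$, then $b_*\ge\delta'|V|$ and we are done. Otherwise $|\Lambda|\le|V|/2$, and we claim that
$$b_*\ge cu^{-3}|\Lambda|.\tag{7}$$
Together with $b_*\ge\psi(\{o\})-|\Lambda|$, this proves (b).

Put $w(y)=\mathbb P_\varepsilon(y\in\Psi_t(\Lambda))$. Apply Lemma 4(a) to each of the two stages. The law of total variance gives $\partial_\varepsilon w\ge cw(1-w)$. Integrating and using (a),
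$$b_*\ge\psi(\Lambda)-\sum_yw(y)\ge\frac cu\sum_yw(y)(1-w(y)).\tag{8}$$
If $w<3/4$ everywhere, (7) follows from (8) and (a). If $w\ge3/4$ everywhere, then $V$ is finite and $b_*\ge\frac34|V|-|\Lambda|\ge|\Lambda|/2$.

In the remaining case there are neighbours $y,y'$ with $w(y)\ge3/4>w(y')$. Then $\mathbb P(y\in X^\Lambda_{t+s})\ge3/(4u)$. A vertex changes state at bounded rate, so for $h=c/u$ we have $\mathbb P(y\in X^\Lambda_{t+s-h})\ge1/(2u)$. With probability at least $ch$, the only mark at $y$ or $y'$ in the remaining time is one that passes activity from $y$ to $y'$. Therefore $cu^{-2}\le w(y')<3/4$.

The function $w$ is constant on the orbit $O$ of $y'$ under the stabiliser of $\Lambda$. We have $|O|\ge|\Lambda|$. To see this, let $x$ send unit mass to $z$ if some automorphism $g$ has $x\in g\Lambda$ and $z=gy'$. Each vertex sends $|O|$ and receives at least $|\Lambda|$. Summing over $O$ in (8) proves (7). $\square$

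## 5. Renormalisation and locality

Put $L_u=\lfloor\exp(u^{1/4})\rfloor$.

**Proposition 8.** Assume $\mathsf H(u,s,\varepsilon)$, and put $\varepsilon'=\varepsilon+3/u$. The following hold for both processes and all finite $A$.

(a) $q^{\varepsilon'}_{L_ur}(A)\le q^\varepsilon_r(A)+\exp(-u^{1/4})$.

(b) $q^{\varepsilon'}_{L_ur}(A)\le\exp(-e^{-Cr}|A|)$.

(c) If $|V|\ge e^{Cr}$ and $u'$ is an integer with $u^2\le u'\le u^{512}$, then $\mathsf H(u',s',\varepsilon')$ holds for some $s'\in[s,(u')^9s]$.

*Proof.* Run the boosted process at parameter $\varepsilon+2/u$. Lemma 6 compares it with $X$ at $\varepsilon'$, with $\eta=e^{-cu}$. In particular, $(1-\eta)^{L_u}\ge1/2$.

(a) The boosted process dies before its first window with probability at most $q_r^\varepsilon(A)$. If it is alive at the start of a window, then by $\mathsf H$ it is alive at the start of the next with probability at least $1-\delta$. Finally, $L_u(\delta+\eta)\le\exp(-u^{1/4})$.

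(b) Let $Z_0=A$, and let $Z_\ell$ be the state at the end of the $\ell$th window. Condition on the positions of all windows. Then $Z_{\ell+1}=\Psi_{t_\ell}(Z_\ell)$, where the gaps satisfy $t_\ell\le2r-2s$. Put
$$M=u\sup_{t\le2r-s}\mu^{\varepsilon+1/u}(t)\le e^{Cr},\qquad a=\frac c{uM}.$$
Apply Lemma 4(c) twice. First apply it to the $u$ copies in a window, with $F$ the size of their union. Then apply it to the preceding gap, with $F=\mathbb E_{\varepsilon+1/u}|\Phi(\cdot)|$. By additivity, the increments are at most $M$ in both cases. For $0\le a'\le a$ and $t\le2r-2s$ we obtain
$$\mathbb E_{\varepsilon+2/u}\,e^{-a'|\Psi_t(A)|}\le\exp\big(-a'\,\mathbb E_{\varepsilon+1/u}|\Psi_t(A)|\big).\tag{9}$$

Let $a_\ell=\frac a2(1-2\delta)^{-\ell}$, which is at most $a$ for $\ell\le L_u+1$. By (9) and Lemma 7(a), $W_\ell=e^{-a_\ell|Z_\ell|}$ is a supermartingale in this range. Therefore
$$\mathbb P(Z_{L_u+1}=\emptyset)\le e^{-a|A|/2},\tag{10}$$
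for any sequence of gaps bounded by $2r-2s$. Lemma 6 now gives (b).

(c) Call the gap between windows $\ell$ and $\ell+1$ *long* if their indices $i$ are $0$ and $J-1$ respectively. This has probability $u^{-6}$, independently over odd $\ell$. A long gap has length $t\ge2r-2s-2$. Submultiplicativity and the second inequality of Lemma 7(a) then give, at parameter $\varepsilon+1/u$,
$$\mathbb E|\Psi_t(\{o\})|\ge\mu(t+s)\ge c\mu(2r-s)\ge cM/u^2.$$

The assumption on $|V|$ ensures that $\delta|V|\ge M$. So for a long gap, the last term in Lemma 7(b), with $\delta'=\delta$, is at least $cu^{-5}M$. By (9), at a long gap and on $\{Z_\ell\neq\emptyset\}$,
$$\mathbb E[W_{\ell+1}\mid Z_\ell]\le e^{-cu^{-6}}W_\ell.$$

Start from $\{o\}$ and set $L=u^{12}u'$. Averaging over the positions of the windows,
$$\mathbb E[W_L;\,Z_L\ne\emptyset]\le(1-cu^{-12})^{\lfloor L/2\rfloor}\le e^{-cu'}.$$
By (6) and the argument for (a), $\mathbb P(Z_L\neq\emptyset)\ge1/(2u)-L\delta$. So, with $K=u'/(ua)$,
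$$\mathbb P(|Z_L|\ge K)\ge\frac1{2u}-L\delta-e^{u'/u-cu'}\ge\frac1{3u}.\tag{11}$$

Set $s'=Lr\in[s,(u')^9s]$ and $L'=4(u')^3L$. Then $L'r\ge2(u')^3(s'+1)$ and $L+L'\le L_u$. Run $u'$ independent boosted processes from $o$ for $L$ rounds. Take their union, and run one boosted process from it for $L'$ further rounds.

By (11), some copy has $|Z_L|\ge K$, except with probability $e^{-u'/(3u)}$. Apply (10) to the descendants of the first such set. The whole system dies with probability at most
$$e^{-u'/(3u)}+e^{-u'/(2u)}\le2e^{-u'/(3u)}.$$

It remains to remove the boosting. In the unboosted system at $\varepsilon'$, let $B$ be the set of vertices at time $s'$ that have descendants after the further time $L'r$. This system dies with probability $\mathbb E[q_{s'}(\{o\},B)^{u'}]$.

Apply Lemma 6 inside this expectation, and move the exponent $(1-\eta)^L$ outside by Jensen's inequality. Then apply Lemma 6 to the last $L'$ rounds. The death probability is at most
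$$\big(2e^{-u'/(3u)}\big)^{1/2}\le\exp(-(u')^{1/3}),$$
because $u'/u\ge\sqrt{u'}$. This is $\mathsf H(u',s',\varepsilon')$. $\square$

Put $T_*=\exp((\log|V|)^2)$. If $V$ is infinite, then $T_*=\infty$, and $q_\infty$ denotes the probability of eventual extinction.

**Proposition 9 (finite-size criterion).** Assume $\mathsf H(u_0,s_0,\varepsilon_0)$. There are $n_0,C_0$, depending only on $\gamma,d,u_0,s_0$, with the following property. If $n_0\le|V|\le\infty$ and $\varepsilon\ge\varepsilon_0+6/u_0$, then both processes satisfy
$$q^\varepsilon_{T_*}(\{o\})\le1-\frac1{4u_0},\qquad q^\varepsilon_{T_*}(A)\le\frac{C_0}{|A|^2}\quad(0<|A|<\infty).\tag{12}$$
If $n=|V|$ is finite, then also $\mathsf H(u,s,\varepsilon)$ holds for some $u\ge(\log n)^{10}$ with $u,s\le(\log n)^{500}$.

*Proof.* Let $u_j=u_0^{2^j}$ and $\varepsilon_j=\varepsilon_0+\sum_{i<j}3/u_i\le\varepsilon$. Let $j_*$ be the largest $j$ with $s_0u_j^{22}\le\log|V|$, and put $j_*=\infty$ if $V$ is infinite.

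We claim that $\mathsf H(u_j,s_j,\varepsilon_j)$ holds for all $j\le j_*+9$, with $s_0\le s_j\le s_0u_j^{18}$. These bounds give round lengths $r_j\le2s_0u_j^{21}$, so Proposition 8(c) applies whenever $j\le j_*$. Taking $u'=u_j^2$ gives the induction up to $j_*+1$. The last eight indices are reached directly from $j_*$, since $u_{j_*+9}=u_{j_*}^{512}$.

If $V$ is finite and large, the definition of $j_*$ gives
$$(\log n)^{10}\le u_{j_*+9}\le(\log n)^{24}.$$
This proves the last assertion. It also shows that $L_{u_j}r_j\ge T_*$ for $j=j_*+9$.

Since $u_0\ge u_*$, we have $L_{u_j}r_j\ge r_{j+i}$ for $1\le i\le9$, whenever these are defined. Iterating Proposition 8(a) gives, for every $j\le j_*+9$,
$$q^\varepsilon_{T_*}(A)\le q^{\varepsilon_j}_{r_j}(A)+2\exp(-u_j^{1/4}).\tag{13}$$
Taking $j=0$ and using (6) proves the first bound in (12).

For large $A$, let $j\le j_*$ be the largest index with $s_0u_j^{22}\le\log|A|$. Proposition 8(b) at stage $j$ gives
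$$q^{\varepsilon_{j+9}}_{r_{j+9}}(A)\le\exp(-|A|^{1/2}).$$
Also $u_{j+9}\ge(\log|A|)^{10}$. Now (13) at index $j+9$ proves the second bound. Smaller sets are covered by the choice of $C_0$. $\square$

**Lemma 10.** Let $G_k\to G$, with each $G_k$ unimodular and $G$ infinite, and let $\gamma<\gamma_c(G)$. There are $\alpha>0$ and $u_0,s_0$ such that, for all large $k$, the conclusions of Proposition 9 hold on $G_k$ for every $\varepsilon\ge-4\alpha$.

*Proof.* By Lemma 5, for small $\alpha$ both processes on $G$ survive at $\varepsilon_0=-5\alpha$ with probability at least some $\theta>0$. Choose $u_0\ge\max(u_*,6/\alpha)$ with $(1-\theta/2)^{u_0}\le\delta/4$, where $\delta=\exp(-u_0^{1/3})$.

By Lévy's zero–one law, $q_\infty(X_s^o)\to0$ on survival as $s\to\infty$. So for large $s_0$, each copy of $X^o_{s_0}$ has $q_\infty(X^o_{s_0})\le\delta/4$ with probability at least $\theta/2$. The probability in $\mathsf H(u_0,s_0,\varepsilon_0)$ is then at most $\delta/2$ on $G$.

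This probability involves only a fixed finite time. The condition therefore holds on $G_k$ for large $k$. $\square$

**Proof of Theorem 2.** If $\gamma<\gamma_c(G)$, Lemma 10 and (12) give survival on $G_k$ for large $k$. If $\gamma>\gamma_c(G)$, Lemma 5 gives a time $t$ with $\mu(t)<1$ on $G$. The same holds on $G_k$ for large $k$, which implies extinction. $\square$

## 6. A last-exit inequality

In this section $X=\xi$.

**Proposition 11.** For $T<\infty$, put
$$\theta=1-q_T(\{o\}),\qquad R=\sum_{0\le j<|V|}\ \sup_{|B|=j}q_T(B).$$
For every finite $A$,
$$-\partial_\varepsilon\log q_T(A)\ge c\,\theta|A|/R.$$

*Proof.* Use the construction of Section 2.2, and write $\xi=\xi^A$. Let $e(S,t)$ be the probability, given $\omega^1$, that some $\omega^2$-open path from $S$ at time $t$ reaches time $T$ and avoids $\mathcal C$ throughout $[t,T]$. Define
$$\mathcal E=\sum_{(x,t)}e(\{x\},t)+\int_0^T\sum_{x\in\xi_t}\ \sum_{\text{firing marks }(x,S)}e(S,t)\,dt.$$
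The first sum is over the $\omega^1$-marks at points $(x,t)$ with $t\le T$ and $x\in\xi_{t-}$. We will prove
$$\mathbb E[\mathcal E;\ \xi_T=\emptyset]\le C\int_0^T\pi(t)\,dt,\qquad\mathcal E\ge\frac{\theta|A|}{2R}\ \text{ on }\{\xi_T=\emptyset\},\tag{14}$$
where $\pi$ has target $V$. With Lemma 4(b), this proves the proposition.

*Upper bound.* Define $Y_t$ using $\omega$. An $\omega^2$-open path avoiding $\mathcal C$ is $\omega$-open, so $e(S,t)\le\mathbb P(S\cap Y_t\ne\emptyset\mid\omega^1)$. On $\{\xi_T=\emptyset\}$ we have $\xi_t\cap Y_t=\emptyset$ for all $t$.

The contribution of the first sum is therefore at most the expected number of $\omega$-marks $(x,t)$ with $\xi_{t-}\cap Y_t=\{x\}$. By the Mecke formula, this is at most $C\int_0^T\mathbb P(|\xi_t\cap Y_t|=1)\,dt$. The integrand is the contribution of the leak marks to $\pi(t)$.

The contribution of the integral is bounded by counting firing marks $(x,S)$ with $x\in\xi_t$, $\xi_t\cap Y_t=\emptyset$ and $S\cap Y_t\ne\emptyset$. These marks are also counted by $\pi(t)$.

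*Lower bound.* Fix $\omega^1$ with $\xi_T=\emptyset$. Order $V$ by independent uniform labels. For each $z\in V$, keep the $\omega^2$-process started from $z$ as an ordered list. At a mark $(x,S)$, replace the entry $x$ by the elements of $S$ in label order. Then delete repetitions, keeping first occurrences.

If this process survives to time $T$, let $p_z(t)$ be the first entry at time $t$ that has an $\omega^2$-open path to time $T$. Then $p_z$ is itself an open path. Indeed, at each mark the entries before $p_z(t-)$ produce no surviving entry, while $p_z(t-)$ produces at least one.

Let $B_z(x,t)$ be the set of entries that precede $x$ in the list of $z$ at time $t-$. Put
$$D(x,t)=\sum_{z:\ x\text{ is in the list of }z\text{ at }t-}q_T(B_z(x,t)).$$
Different entries of one list have different numbers of predecessors. Mass transport therefore gives
$$\mathbb ED(x,t)=\mathbb E\sum_{y\text{ in the list of }o\text{ at }t-}q_T(B_o(y,t))\le R.\tag{15}$$

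For a surviving $z\in A$, the path $p_z$ starts in $\mathcal C$ and ends outside it. Let $t$ be the time of its last exit, and put $x=p_z(t-)\in\xi_{t-}$. There are two possibilities.

- An $\omega^1$-mark removes $x$ from $\xi$ while the path stays at $x$. In this case put $S=\{x\}$.
- An $\omega^2$-firing mark $(x,S)$ moves the path.

In both cases, $B_z(x,t)$ has no $\omega^2$-descendants at time $T$, and an $\omega^2$-open path from $(S,t)$ reaches time $T$ avoiding $\mathcal C$. Given the labels and $\omega^2$ up to time $t$, inequality (2) bounds the probability of these two events together by $q_T(B_z(x,t))\,e(S,t)$.

Sum over $z$ and over possible exits, using the Mecke formula for exits of the second kind. Firing rates are at most 2, so (15) bounds the result by $2R\mathcal E$. The expected number of surviving $z\in A$ is $\theta|A|$. This proves (14). $\square$

In the setting of Lemma 10, the bounds (12) keep $\theta/R$ bounded below, uniformly over finite $T\le T_*$, over $\varepsilon\ge-4\alpha$, and over large $k$. Integrate Proposition 11 over $[-4\alpha,-3\alpha]$. We obtain $\beta\in(0,1)$ such that, on $G_k$ for all large $k$,
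$$q^\varepsilon_{T_*}(A)\le\beta^{|A|}\qquad\text{for all finite }A\text{ and all }\varepsilon\ge-3\alpha.\tag{16}$$

**Proof of Theorem 3.** Take $G_k=G$ and $\varepsilon=0$ in (16). $\square$

## 7. Proof of Theorem 1

We work on $G_k$ for large $k$, and write $V=V_k$ and $\tau=\tau_k$. Here $q$ refers to $\xi$ and $\hat q$ to $\hat\xi$. Constants may now depend on $G$.

### 7.1 The metastable phase

Assume $\gamma<\gamma_c(G)$, and take $\alpha$ and $u_0$ from Lemma 10.

**Step 1: any vertex can reach any other in polynomial time.** Proposition 9 gives $\mathsf H(u,s,-4\alpha)$, with $u$ and $r$ bounded by powers of $\log n$ and with $\delta\le\exp(-(\log n)^3)$. Run the corresponding boosted process from a vertex $x$, at parameter $-3\alpha$.

Take $\delta'=n^{-2}$ in Lemma 7(b). For large $n$ the minimum there equals $\delta'n$. So on $\{Z_\ell\neq\emptyset\}$,
$$\mathbb E\big[n-|Z_{\ell+1}|\ \big|\ Z_\ell\big]\le(1-n^{-2})(n-|Z_\ell|)+\delta n.$$
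With $L=n^3$, it follows that
$$\mathbb P(Z_L\notin\{\emptyset,V\})\le\mathbb E\big[n-|Z_L|;\,Z_L\ne\emptyset\big]\le ne^{-n}+\delta n^3=o(1).$$

By (12), $\mathbb P(Z_L\neq\emptyset)\ge1/(4u_0)-L\delta$. Given $Z_L=V$, a vertex $y$ is active at the end of the round with probability at least $1/(4u_0)$, by (12) for the dual. Lemma 6, whose error $L\eta$ is $o(1)$, now gives
$$\mathbb P_{-2\alpha}(y\in\xi^x_{n^3r})\ge1/(20u_0^2)\qquad\text{for all }x,y.\tag{17}$$

**Step 2: large sets connect.** Apply Lemma 6 again, between the parameters $-2\alpha$ and $0$. Use one round with window length $n^3r$, with $N=n^2$ and with $J=n^4$. The round has length $T\le n^8$, and $\eta\le e^{-cn^2}$.

The boosted process can fail to join $A$ to $B$ in only three ways. The process from $A$ may die before the window, or the dual from $B$ may die before reaching it. Otherwise, all $n^2$ copies must fail to join a chosen pair of vertices across the window. By (17),
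$$q^0_T(A,B)\le q_T^{-2\alpha}(A)+\hat q_T^{-2\alpha}(B)+e^{-n}\qquad\text{for all }A,B.\tag{18}$$

**Step 3: the lifetime.** Choose a constant $\beta_0\in(0,\beta]$ with $\beta_0\le q_1^{-2\alpha}(\{o\})$. By (1) and (16),
$$\mathbb E_{-2\alpha}\,\beta_0^{|\xi_T^V|}\le q^{-2\alpha}_{T+1}(V)\le\beta^n.$$
Jensen's inequality then gives $\mathbb E_{-2\alpha}\,\beta^{|\xi_T^V|}\le e^{-cn}$.

In (18), let $B$ contain each vertex independently with probability $1-\beta$. By duality, $\mathbb E\hat q_T^{-2\alpha}(B)=\mathbb E_{-2\alpha}\,\beta^{|\xi_T^V|}$. Hence, by (16),
$$\mathbb E_0\,\beta^{|\xi_T^A|}\le\beta^{|A|}+e^{-cn}\qquad\text{for all }A.$$
Iterating, $\mathbb P(\tau\le jT)\le\beta^n+je^{-cn}$. This proves the exponential lower bound.

For the upper bound, in each unit of time there is probability at least $e^{-Cn}$ that every vertex leaks and none fires.

**Step 4: the exponential law.** Let $S_k(t)=\mathbb P(\tau>t)=\mathbb P(\hat\xi_t^V\ne\emptyset)$. Monotonicity in the initial set gives $S_k(t+t')\le S_k(t)S_k(t')$. Since $S_k(2\mathbb E\tau)\le1/2$, the variables $\tau/\mathbb E\tau$ are uniformly integrable. Take a subsequential limit law. It has mean 1; call its tail function $S$.

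Apply (18) to $\xi_t^V$ and an independent copy of $\hat\xi_{t'}^B$, and use (12). For every $B$ and $K$,
$$\mathbb P(\xi^V_{t+T+t'}\cap B\ne\emptyset)\ge\mathbb P(|\xi_t^V|>K)\,\mathbb P(|\hat\xi_{t'}^B|>K)-2C_0K^{-2}-e^{-n}.\tag{19}$$
In either process, a set of size at most $K$ dies within unit time with probability at least some $c_K>0$. Therefore
$$\mathbb P(0<|X^V_t|\le K)\le c_K^{-1}\big(S_k(t)-S_k(t+1)\big).\tag{20}$$

Take $B=V$, $t=a\mathbb E\tau$ and $t'=a'\mathbb E\tau$, where $a$, $a'$ and $a+a'$ are positive continuity points of $S$. By Step 3, $T=o(\mathbb E\tau)$, and the right side of (20) tends to zero at both $t$ and $t'$. Letting $k\to\infty$ and then $K\to\infty$ gives $S(a+a')\ge S(a)S(a')$.

Thus $S$ is multiplicative. Since the mean is 1, $S(a)=e^{-a}$.

**Step 5: the density.** By duality, $\rho$ is the survival probability of $\hat\xi^o$ on $G$. It is positive by Lemma 5. On survival $|\hat\xi_t^o|\to\infty$, because sets of bounded size die with probability bounded below.

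The mean density $\mathbb P(o\in\xi_t^V)$ decreases in $t$. Apply (19) with $B=\{o\}$, $t=a\mathbb E\tau$ and $t'$ fixed. Let $k\to\infty$, then $t'\to\infty$, then $K\to\infty$, and finally $a\downarrow0$. This gives
$$\liminf_k\mathbb E|\xi^V_{t_k}|/n\ge\rho.$$

For fixed $t$ and large $k$, $|\xi^V_{t_k}|$ is stochastically dominated by $|\xi^V_t|$. At time $t$, the states of distant vertices are asymptotically independent, uniformly in $k$. So $|\xi_t^V|/n$ converges in probability to the density at time $t$ on $G$, and that density decreases to $\rho$.

Hence $\mathbb P(|\xi^V_{t_k}|/n>\rho+\iota)\to0$ for every $\iota>0$. Together with the lower bound on the mean, this proves convergence in probability and completes (b).

### 7.2 The deterministic phase

Assume $\gamma>\gamma_c(G)$. Then $0<\kappa<\infty$, by Lemma 5 and the bound $\mu(t)\ge e^{-Ct}$. The function $\theta(t)=\mathbb P(\xi_t^o\ne\emptyset)$ is supermultiplicative on any transitive graph, and $\theta\le\mu$.

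We first show that $\theta$ also decays at rate $\kappa$ on $G$. Choose $t_0$ with $\mu(t_0)<1$. By Section 2.2, $|\xi^o_{jt_0}|$ is dominated by a subcritical Galton–Watson process whose offspring law has all moments. Hence $\sup_j\mathbb E|\xi^o_{jt_0}|^p<\infty$ for every $p$. Hölder's inequality gives $\mu(jt_0)\le C_p\,\theta(jt_0)^{1-1/p}$, and we let $p\to\infty$.

Fix $0<\iota<\min(1,\kappa)$. There is a time $h$ such that, on $G$,
$$e^{-(\kappa+\iota)h}<\theta(h)\le\mu(h)<e^{-(\kappa-\iota)h}.$$
For some small $\alpha>0$, these inequalities persist on $G_k$ for large $k$, at both $\varepsilon=0$ and $\varepsilon=-\alpha$. Super- and submultiplicativity then give, with constants depending on $\iota$,
$$c\,e^{-(\kappa+\iota)t}\le\theta^\varepsilon(t)\le\mu^\varepsilon(t)\le C\,e^{-(\kappa-\iota)t}\qquad(t\ge0).$$

A union bound gives $\mathbb P(\tau>t)\le Cne^{-(\kappa-\iota)t}$. In particular, $\tau/\log n$ is uniformly integrable.

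For the other direction, apply Lemma 4(c) to the dual process with $F=|\cdot|$. Since $\mathbb E_{-\alpha}|\hat\xi_t^V|=n\theta^{-\alpha}(t)$ and $\mu^{-\alpha}$ is bounded,
$$\mathbb P(\tau\le t)=\mathbb P(\hat\xi_t^V=\emptyset)\le\exp\big(-cn\,e^{-(\kappa+\iota)t}\big).$$
As $\iota$ is arbitrary, these two bounds prove (a). $\square$

## References

1. P. A. Ferrari, A. Galves, I. Grigorescu, E. Löcherbach, *Phase transition for infinite systems of spiking neurons*, J. Stat. Phys. (2018).
2. M. André, *A result of metastability for an infinite system of spiking neurons*, J. Stat. Phys. (2019); *Convergence of the temporal averages of a metastable system of spiking neurons*, Stochastic Process. Appl. (2023).
3. M. André, L. Planche, *The effect of graph connectivity on metastability in a stochastic system of spiking neurons*, Stochastic Process. Appl. (2021).
4. C. Romaro, F. A. Najman, M. André, *A numerical study of the time of extinction in a class of systems of spiking neurons*, arXiv:1911.02609.
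5. A. M. B. Nascimento, *Multiple phase transitions for an infinite system of spiking neurons*, arXiv:2102.03416.
6. M. Cassandro, A. Galves, E. Olivieri, M. E. Vares, *Metastable behavior of stochastic dynamics: a pathwise approach*, J. Stat. Phys. (1984); R. Schonmann, *Metastability for the contact process*, J. Stat. Phys. (1985).
7. R. Durrett, X.-F. Liu, *The contact process on a finite set*, and R. Durrett, R. Schonmann, part II, Ann. Probab. (1988).
8. T. Mountford, *A metastable result for the finite multidimensional contact process*, Canad. Math. Bull. (1993).
9. C. Bezuidenhout, G. Grimmett, *The critical contact process dies out*, Ann. Probab. (1990).
10. J.-C. Mourrat, D. Valesin, *Phase transition of the contact process on random regular graphs*, Electron. J. Probab. (2016); S. Lalley, W. Su, *Contact processes on random regular graphs*, Ann. Appl. Probab. (2017).
11. T. Mountford, J.-C. Mourrat, D. Valesin, Q. Yao, *Exponential extinction time of the contact process on finite graphs*, Stochastic Process. Appl. (2016).
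12. B. Jahnel, L. Lüchtrath, C. Mönch, *Phase transitions for contact processes on sparse random graphs via metastability and local limits*, arXiv:2505.22471; building on D. Nam, O. Nguyen, A. Sly, arXiv:1910.13958.
13. M. Aizenman, P. Jung, *On the critical behavior at the lower phase transition of the contact process*, ALEA (2007).
14. J. M. Swart, *A simple proof of exponential decay of subcritical contact processes*, Probab. Theory Related Fields (2018).
15. C. Campailla, J. M. Swart, *Equivalence of finite and infinite survival and sharpness of the phase transition for additive particle systems*, arXiv:2611.11441.
16. P. Easo, *Sharpness and locality for percolation on finite transitive graphs*, arXiv:2408.12039.
17. P. Easo, T. Hutchcroft, *The critical percolation probability is local*, arXiv:2310.10983.
18. S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov, V. Tassion, *Supercritical sharpness of percolation*, arXiv:2603.03257.
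19. Y. O. Hamidoune, *An isoperimetric method in additive theory*, J. Algebra (1996).
20. R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press (2016).
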